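\documentclass{amsart}
\usepackage{amssymb, amsmath, amsfonts, amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cU}{\mathcal{U}}

\newtheorem{theorem}{Theorem}
\newtheorem{Lemma}[theorem]{Lemma}

\title{An undecidable mutation class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
No algorithm decides whether two quivers are mutation equivalent. This settles a problem of Fomin, Williams and Zelevinsky in the negative. Likewise, no algorithm decides whether two upper cluster algebras are isomorphic as algebras. In both statements, one of the two quivers can be a fixed quiver with $261$ vertices, none of them frozen.
\end{abstract}

\maketitle

Let $B=(b_{kl})$ be a skew-symmetric $n\times n$ integer matrix. We regard it as a quiver with $[b_{kl}]_+$ arrows from $k$ to $l$, where $[b]_+=\max(b,0)$. \emph{Mutation} at the vertex $j$ negates row $j$ and column $j$, and adds
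\[ [b_{kj}]_+[b_{jl}]_+ - [-b_{kj}]_+[-b_{jl}]_+ \]
to each remaining entry $b_{kl}$. Two matrices are \emph{mutation equivalent} if a sequence of mutations and a renumbering of the vertices takes one to the other. Attach indeterminates $x_1,\dots,x_n$ to the vertices, and put
\[ P_k=\prod_l x_l^{[b_{kl}]_+}+\prod_l x_l^{[-b_{kl}]_+}, \qquad x'_k=\frac{P_k}{x_k}. \]
To mutate the \emph{seed} $(x,B)$ at $k$, one mutates $B$ and replaces $x_k$ by $x'_k$. The $n$-tuples of rational functions reached by repeating this are the \emph{clusters}, and their members are the \emph{cluster variables}. The \emph{upper cluster algebra} $\cU(B)$ of~\cite{CA3} consists of the elements of $\CC(x_1,\dots,x_n)$ which are Laurent polynomials in every cluster. It contains all the cluster variables~\cite{CA1}.

This note proves the following.

\begin{theorem}\label{main}
There is a skew-symmetric $261\times 261$ integer matrix $B_0$ for which neither of the following problems can be solved by an algorithm. The input is a skew-symmetric integer matrix $B$ of the same size.
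\begin{enumerate}
\item Decide whether $B$ is mutation equivalent to $B_0$.
\item Decide whether $\cU(B)$ and $\cU(B_0)$ are isomorphic as $\CC$-algebras.
\end{enumerate}
\end{theorem}

An effective test for mutation equivalence is requested in~\cite[Problem 2.8.2]{FWZ}. Such a test exists for three vertices~\cite{ABBS}. Fomin and Neville~\cite{FN} found arbitrarily long cycles of mutations once there are four vertices, and Soukup~\cite{Sou} proved that some related questions about quivers with frozen vertices are NP-hard.

Writing down mutations that carry out a computation in a group turns out to be easy. The difficulty is to show that no other mutations give a shortcut. For this we use the degree count behind Speyer's example of an upper cluster algebra that is not finitely generated~\cite{Spe}. That count shows that his algebra has only constants in degree $0$. Pushed up to degree $1$, it lets us recover a whole seed from a grading. Lemmas~\ref{divisibility} and~\ref{lowdegree} below are modeled on Lemmas~1 and~2 of~\cite{Spe}.

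We start from a group with unsolvable word problem. Let $W$ be the free product of seven groups of order $2$, with generators $\sigma_1,\dots,\sigma_7$. A \emph{reflection} is a conjugate of a generator.

\begin{Lemma}\label{group}
There are reflections $\rho_i$ and $\rho'_i$, for $1\le i\le 30$, with $\rho_i=\rho'_i=\sigma_i$ for $i\le 7$, such that the quotient $G$ of $W$ by the relations $\rho_i=\rho'_i$ has unsolvable word problem. The pairs $(\rho_i,\rho'_i)$ generate the group of all $(w,w')\in W\times W$ for which $w$ and $w'$ have the same image in $G$.
\end{Lemma}

\begin{proof}
Borisov~\cite{Bor} gives a finitely presented group with twelve relations and unsolvable word problem. By~\cite{HNN}, it embeds in a group $\Gamma=\langle \mathsf a,\mathsf b\mid R_1,\dots,R_{12}\rangle$, whose word problem is then unsolvable too. Let $F$ be the free group on $\mathsf a$ and $\mathsf b$. Following Mihailova~\cite{Mih}, let $A\subset F\times F$ be generated by the fourteen elements $(\mathsf a,\mathsf a)$, $(\mathsf b,\mathsf b)$ and $(1,R_j)$. Then $(1,R)$ lies in $A$ exactly when $R$ is trivial in $\Gamma$.

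Embed $F\times F$ in the direct product $K=\langle\sigma_1,\sigma_2,\sigma_3\rangle\times\langle\sigma_4,\sigma_5,\sigma_6\rangle$, using the free generators $\sigma_1\sigma_2$, $\sigma_1\sigma_3$ in the first factor and $\sigma_4\sigma_5$, $\sigma_4\sigma_6$ in the second. Let $u_1,\dots,u_{14}$ be words in $\sigma_1,\dots,\sigma_6$ representing the generators of $A$. Our thirty relations are
\[ \sigma_i=\sigma_i \ \ (i\le 7), \qquad \sigma_i\sigma_j\sigma_i=\sigma_j \ \ (i\le 3<j\le 6), \qquad u_j\sigma_7u_j^{-1}=\sigma_7 \ \ (j\le 14). \]
They present the amalgam $G=K*_A(A\times\langle\sigma_7\rangle)$. By the normal form for amalgams, an element of $K$ commutes with $\sigma_7$ if and only if it lies in $A$. So a solution of the word problem in $G$ would give one in $\Gamma$.

The group generated by the pairs $(\rho_i,\rho'_i)$ contains the diagonal of $W\times W$. It therefore contains the elements $(1,\rho_i\rho'_i)$ and all their conjugates, which generate $1\times\ker(W\to G)$. The last assertion follows.
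\end{proof}

Let $L$ be the lattice with basis $\gamma_1,\dots,\gamma_7$ and the symmetric form given by $(\gamma_i,\gamma_i)=2$ and $(\gamma_i,\gamma_j)=-2$ for $i\ne j$. All values of the form are even. It is nondegenerate, since its eigenvalues are $4$ and $-10$. The rule $\sigma_i(y)=y-(y,\gamma_i)\gamma_i$ defines the geometric representation of the Coxeter group $W$, which is faithful~\cite[\S5.4]{Hum}. Choose $\beta_i,\beta'_i\in L$ of square $2$ with
\[ \rho_i(y)=y-(y,\beta_i)\beta_i, \qquad \rho'_i(y)=y-(y,\beta'_i)\beta'_i, \]
taking $\beta_i=\beta'_i=\gamma_i$ for $i\le 7$. The group $W^3$ acts on the orthogonal sum $L^3$. Let $H\subset W^3$ be generated by the elements $T_i=(\rho_i,\rho_i,\rho'_i)$. By Lemma~\ref{group},
\begin{equation}\label{membership}
(1,1,g)\in H \quad\text{if and only if}\quad g \text{ is trivial in } G.
\end{equation}

We now construct a matrix $B(h)$ for each $h\in W^3$. A \emph{node} is a triple $s=(i,e_1,e_2)$ with $1\le i\le 30$ and $e_1,e_2\in\{\pm1\}$. The four nodes with a given $i$ form \emph{block $i$}. Put
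\[ r_s=(e_1\beta_i,\ e_2\beta_i,\ e_1e_2\beta'_i)\in L^3. \]
The $r_s$ span $L^3\otimes\QQ$, and they sum to zero over each block. For $s$ in block $i$ and $t$ in block $j$, put
\begin{equation}\label{cartan}
a_{st}=\tfrac14(r_s,r_t)+\tfrac14(\beta'_i,\beta'_j)-N_{ij},
\end{equation}
where $N_{ij}=N_{ji}$ are integers and $N_{ii}=0$. If $s=(i,e_1,e_2)$ and $t=(j,e_1\eta_1,e_2\eta_2)$, the first two terms add up to
\[ \tfrac14\big((\eta_1+\eta_2)(\beta_i,\beta_j)+(1+\eta_1\eta_2)(\beta'_i,\beta'_j)\big). \]
Hence $a_{st}$ is an integer, $a_{ss}=2$, and $a_{st}=0$ for distinct nodes of one block. Choose the remaining $N_{ij}$ so that
\begin{itemize}
\item $a_{st}\le -100$ whenever $s$ and $t$ are in different blocks, and
\item for such $s$ and $t$, the value of $a_{st}$ determines the unordered pair of blocks.
\end{itemize}

Next choose an \emph{invertible} skew-symmetric matrix $(c_{st})$, with $c_{st}=0$ inside each block and $c_{st}=\pm a_{st}$ between different blocks. To see that one exists, view the Pfaffian as a multilinear polynomial in the signs. It has a nonzero term for each perfect matching of the $120$ nodes which never pairs two nodes of one block. Such matchings exist, and a nonzero multilinear polynomial cannot vanish at every choice of signs.

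Finally, the three copies of $\gamma_1,\dots,\gamma_7$ form a basis of $L^3$. For $1\le k\le 21$, let $y_k$ be $k$ times the $k$th vector of this basis. The vertices of $B(h)$ are $21$ \emph{markers} $k$, and two \emph{core vertices} $s^+$ and $s^-$ for each node $s$. The entries are
\[ b_{s^{\epsilon}t^{\eta}}=\epsilon\eta\,c_{st}, \qquad b_{k\,s^+}=b_{k\,s^-}=(hy_k,r_s), \qquad b_{kl}=0 \ \text{ for markers $k$, $l$}. \]
This is a connected quiver with $261$ vertices, and we may mutate at any of them. Each block has eight vertices, with no arrows among them. We take $B_0=B(1)$.

\begin{Lemma}\label{block}
Mutate $B(h)$ once at each of the eight vertices of block $i$, and then exchange the names $s^+$ and $s^-$ for each node $s$ of that block. The result is $B(T_ih)$.
\end{Lemma}

We call this operation a \emph{block mutation}.

\begin{proof}
First mutate at the two vertices of a single node $s$. On the core, the rows of $s^+$ and $s^-$ are negatives of each other. So their contributions to an entry between two other core vertices cancel. The entries joining $s^\pm$ to the core are negated, and exchanging the names restores them. Thus the core is unchanged.

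Let $k$ be a marker and let $\lambda=b_{k\,s^\pm}$. For $t\ne s$, the entries $b_{k\,t^\pm}$ increase by $[\lambda]_+|c_{st}|-[-\lambda]_+|c_{st}|=\lambda|c_{st}|$. For $t=s$, they become $-\lambda$. In both cases the change is $-a_{st}\lambda$.

These mutations do not affect the rows of the other vertices in the block, so we may add up the changes from its four nodes. For $y\in L^3$, the orthogonality of the characters $e_1$, $e_2$ and $e_1e_2$ gives
\[ \tfrac14\sum_{s\in\text{block }i}(y,r_s)\,r_s=y-T_iy. \]
Since the $r_s$ sum to zero over the block, the last two terms of~\eqref{cartan} drop out, and
\[ (y,r_t)-\sum_{s\in\text{block }i}a_{st}(y,r_s)=(T_iy,r_t). \]
With $y=hy_k$, this is the required formula for row $k$.

It remains to consider two markers $k$ and $l$. The node $s$ adds
\[ 2\big([\lambda]_+[-\mu]_+-[-\lambda]_+[\mu]_+\big), \qquad \lambda=(hy_k,r_s),\quad \mu=(hy_l,r_s), \]
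to $b_{kl}$. This expression changes sign when $\lambda$ and $\mu$ both do. Each of $hy_k$ and $hy_l$ lies in a single summand of $L^3$, so each of $\lambda$ and $\mu$ is a multiple of one of the characters $e_1$, $e_2$, $e_1e_2$. Any two of these characters are simultaneously $-1$ on some element of $\{\pm1\}^2$. Multiplying by that element pairs off the four nodes, and their contributions cancel.
\end{proof}

So $B(h)$ is mutation equivalent to $B_0$ for all $h\in H$. We turn to the converse. The next lemma holds for every $B$. The case of a single vertex goes back to~\cite{CA3}.

\begin{Lemma}\label{divisibility}
Let $I$ be a set of vertices with no arrows among them, and let $f\in\cU(B)$. Write
\[ f=\sum_{m\in\ZZ^I}f_m\prod_{k\in I}x_k^{m_k}, \]
where each $f_m$ is a Laurent polynomial in the variables outside $I$. Then $\prod_{k\in I}P_k^{[-m_k]_+}$ divides $f_m$ in the ring of such Laurent polynomials.
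\end{Lemma}

\begin{proof}
For $k\in I$, the polynomial $P_k$ involves only variables outside $I$, and mutations at other vertices of $I$ do not change it. Fix $m$, and mutate at each vertex of $J=\{k\in I: m_k<0\}$. To expand $f$ in the new cluster, substitute $x_k=P_k/x'_k$ for $k\in J$. Different terms of the sum give different monomials in the new variables indexed by $I$. The coefficient of the monomial coming from $m$ is $f_m\prod_{k\in J}P_k^{m_k}$, so this must be a Laurent polynomial.
\end{proof}

By a \emph{grading} we mean a $\ZZ$-grading of a $\CC$-algebra. If $v\in\ZZ^n$ satisfies $Bv=0$, then setting $\deg x_k=v_k$ makes all cluster variables homogeneous~\cite{Gra}, and so grades $\cU(B)$. Conversely, suppose $\cU(B)$ has a grading in which each $x_k$ is homogeneous, of degree $v_k$. The homogeneous components of $x'_k$ lie in $\cU(B)$. If $P_k$ were not homogeneous, one of them would be a single term of $P_k$ divided by $x_k$, contrary to Lemma~\ref{divisibility}. So every $P_k$ is homogeneous, which says that $Bv=0$.

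\begin{Lemma}\label{kernel}
Grade $\cU(B(h))$ so that the initial cluster variables are homogeneous. Then the marker variables have degree $0$, and $x_{s^+}$ and $x_{s^-}$ have a common degree $v_s$. The polynomials $P_{s^+}$ and $P_{s^-}$ both have degree $p_s=\sum_t|c_{st}|v_t$, and the number $p_s-2v_s$ depends only on the block of $s$.
\end{Lemma}

\begin{proof}
Add and subtract rows $s^+$ and $s^-$ of the equation $B(h)v=0$. We get
\[ \sum_k v_k\,(hy_k,r_s)=0 \qquad\text{and}\qquad \sum_t c_{st}(v_{t^+}-v_{t^-})=0 \]
for all $s$, where $k$ runs over the markers. The $r_s$ span, the form is nondegenerate and the $hy_k$ are independent, so $v_k=0$. The matrix $(c_{st})$ is invertible, so $v_{t^+}=v_{t^-}$. For each $t$ outside the block of $s$, each term of $P_{s^\pm}$ involves exactly one of $x_{t^+}$ and $x_{t^-}$, with exponent $|c_{st}|$. This gives the formula for $p_s$.

The marker rows of $B(h)v=0$ say that $\sum_t v_tr_t=0$. Now $p_s-2v_s=-\sum_t a_{st}v_t$, and the first term of~\eqref{cartan} contributes nothing to this sum. The other terms see only the block of $s$.
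\end{proof}

Since the $r_s$ sum to zero, there is a grading of $\cU(B(h))$ with $v_s=1$ for all $s$. We call it the \emph{standard grading} of the seed. It satisfies the hypotheses of the next lemma.

\begin{Lemma}\label{lowdegree}
In the setting of Lemma~\ref{kernel}, suppose that $v_s\ge1$ and $p_s\ge 2v_s$ for every node $s$. Then every homogeneous element of $\cU(B(h))$ of degree at most $1$ is a polynomial in the initial cluster variables.
\end{Lemma}

\begin{proof}
Let $f\neq 0$ be such an element. For each vertex $k$, write $v_k=\deg x_k$ and $p_k=\deg P_k$, and let $d_k\ge0$ be the power of $x_k$ in the denominator of $f$. If $k$ is a marker, then $p_k\ge2$, because one term of $P_k$ is divisible by some $x_{s^+}x_{s^-}$. So $p_k\ge v_k\ge 0$ for all vertices.

Let $I$ be as in Lemma~\ref{divisibility}, and let $k\in I$ have $d_k>0$. Choose $m$ with $f_m\ne0$ and $m_k=-d_k$, and write $f_m=q\prod_{l\in I}P_l^{[-m_l]_+}$. No $P_l$ is divisible by a variable, so the power of $x_j$ in the denominator of $q$ is at most $d_j$. Hence $\deg q\ge-\sum_{j\notin I}d_jv_j$. Also
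\[ \deg f=\deg q+\sum_{l\in I}\big([-m_l]_+\,p_l+m_lv_l\big), \]
and every summand on the right is nonnegative. Keeping only the summand $l=k$ gives
\begin{equation}\label{count}
1\ \ge\ d_k(p_k-v_k)-\sum_{j\notin I}d_jv_j.
\end{equation}

Let $D=\sum_s v_s$, summed over the nodes. Choose a block whose nodes have the largest total degree, and call it the big block. Let $S_1$ be the sum of $d_kv_k$ over the eight vertices of the big block, and let $S_2$ be the same sum over all other vertices.

Take $I$ to be the big block. For $k\in I$ we have $p_k-v_k\ge v_k$, so~\eqref{count} gives $d_kv_k\le 1+S_2$. Therefore
\[ S_1\le 8(1+S_2). \]
Next let $k$ be a core vertex outside the big block. The nodes of its block have total degree at most $D/2$, so $p_k\ge 50D$. With $I=\{k\}$, inequality~\eqref{count} gives $d_kp_k\le 1+S_1+S_2$. The degrees of all the vertices add up to $2D$, so
\[ S_2\le 2D\cdot\frac{1+S_1+S_2}{50D}\le\frac{9+9S_2}{25}. \]
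Thus $16S_2\le9$, and the integer $S_2$ is zero.

If a vertex $k$ of the big block had $d_k>0$, then~\eqref{count} would now give $1\ge p_k-v_k\ge p_k/2\ge50$. So $d_k=0$ on the whole core. If a marker $k$ had $d_k>0$, then~\eqref{count} with $I=\{k\}$ would give $1\ge p_k\ge2$. So $f$ has no denominator.
\end{proof}

In particular, the standard grading has nothing in negative degree, and its degree $0$ part is the polynomial ring in the $21$ marker variables. It follows that the only units of $\cU(B(h))$ are constants.

An arbitrary isomorphism of algebras is not assumed to respect clusters. The next lemma lets us carry a grading across it nonetheless. It is not needed for part (1) of Theorem~\ref{main} alone.

\begin{Lemma}\label{diagonal}
Suppose that the only units of $\cU=\cU(B)$ are constants. Then every cluster variable is homogeneous for every grading of $\cU$.
\end{Lemma}

\begin{proof}
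Fix a cluster $x$, and let $\Omega=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n}$. A mutation changes $\Omega$ only by a sign. So for $f_1,\dots,f_n\in\cU$, the ratio of $df_1\wedge\dots\wedge df_n$ to $\Omega$ is a Laurent polynomial in every cluster, and lies in $\cU$. When the $f_k$ form a cluster, this ratio is $\pm f_1\cdots f_n$. It follows that the rational $n$-forms $\Theta$ for which every $df_1\wedge\dots\wedge df_n$ lies in $\cU\,\Theta$ are exactly the forms $\Omega/u$ with $0\ne u\in\cU$. This set of forms is intrinsic to $\cU$. Applying this to an automorphism and to its inverse, we see that any automorphism of $\cU$ multiplies $\Omega$ by a unit, hence by a constant.

We use the standard fact that the divisorial valuations of $\CC(x_1,\dots,x_n)$ along which $\Omega$ has a pole are exactly the toric ones (see~\cite[\S1]{GHK}). Up to scaling, these are the valuations $\nu_w$, for $0\neq w\in\ZZ^n$, which send a Laurent polynomial to the minimum of $w\cdot m$ over its exponents $m$. Each is determined by its values on $x_1,\dots,x_n$.

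A grading gives automorphisms $\theta_\lambda$ of $\cU$, for $\lambda\in\CC^\times$, which multiply the degree $j$ part by $\lambda^j$. For each $w$, the valuation $\nu_w\circ\theta_\lambda$ is again toric. Since $x_k$ has finitely many homogeneous components, $\nu_w(\theta_\lambda x_k)$ takes a single value for all but finitely many $\lambda$. So $\nu_w\circ\theta_\lambda$ is a single valuation $\nu$ for all but finitely many $\lambda$. Given $\mu$, pick $\lambda$ with neither $\lambda$ nor $\lambda\mu$ exceptional. This shows that $\nu\circ\theta_\mu=\nu$. Hence $\nu_w=\nu$, and $\nu_w$ is fixed by every $\theta_\lambda$.

So $\theta_\lambda x_k$ has the same Newton polytope as $x_k$, namely a point. It is therefore a scalar multiple of $x_k$ for every $\lambda$, and $x_k$ is homogeneous.
\end{proof}

\begin{Lemma}\label{recover}
Let $x$ and $z$ be $n$-tuples in an algebra $\cU$. Suppose that $\cU$ is the upper cluster algebra of the seed $(x,B)$, and also of the seed $(z,B')$, where $B$ and $B'$ are connected and $n>1$. If $\CC[x_1,\dots,x_n]=\CC[z_1,\dots,z_n]$ then, after renumbering, each $z_k$ is a scalar multiple of $x_k$, and $B'=\pm B$.
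\end{Lemma}

\begin{proof}
Write the elements of $\cU$ in lowest terms over this polynomial ring. The irreducible polynomials which occur in denominators are exactly the $x_k$, up to scalars: no others occur, and $x_k$ occurs in $x'_k$. The same is true of the $z_k$, which proves the first claim.

Let $P'_k$ be the exchange binomial of $(z,B')$ at $k$. Both $P_k/x_k$ and $P'_k/x_k$ lie in $\cU$. By Lemma~\ref{divisibility}, applied to each seed in turn, $P_k$ and $P'_k$ divide each other as Laurent polynomials. The exponents of the two terms of $P_k$ differ by row $k$ of $B$, so row $k$ of $B'$ is plus or minus row $k$ of $B$. By skew-symmetry, adjacent vertices have the same sign. The quiver is connected, so all the signs agree.
\end{proof}

\begin{Lemma}\label{rigid}
Suppose that a renumbering of the vertices which sends markers to markers takes $B(h')$ to $\pm B(h)$. Then $h'=h$.
\end{Lemma}

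\begin{proof}
The $\beta_i$ generate $L$, as do the $\beta'_i$, and $h$ is an isometry of $L^3$. So the greatest common divisor of row $k$ of $B(h)$ is that of the values of $(y_k,\cdot)$ on $L^3$, which is $2k$. Hence every marker is fixed.

Two core vertices are nonadjacent exactly when they lie in the same block, so the blocks are permuted. Every unordered pair of blocks is preserved, by the choice of the $N_{ij}$, so every block is preserved.

Thus for each node $s$ there is a node $t$ in the same block with $(h'y_k,r_s)=\pm(hy_k,r_t)$ for all $k$, the sign being independent of $k$. This says that $h(h')^{-1}r_s=\pm r_t$. Taking $s$ in block $i\le7$, we find that each of the three components of $h(h')^{-1}$ sends $\gamma_i$ to $\pm\gamma_i$, and so commutes with $\sigma_i$. The center of $W$ is trivial, so $h=h'$.
\end{proof}

We can now prove Theorem~\ref{main}. Given a word $g$ in the generators of $W$, put $h'=(1,1,g)$. The matrix $B(h')$ can be computed from $g$. We claim that the following are equivalent:
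\begin{enumerate}
\item[(a)] $g$ is trivial in $G$;
\item[(b)] $B(h')$ is mutation equivalent to $B_0$;
\item[(c)] $\cU(B(h'))\cong\cU(B_0)$ as $\CC$-algebras.
\end{enumerate}
Since $G$ has unsolvable word problem, the theorem follows from this claim. By~\eqref{membership} and Lemma~\ref{block}, (a) implies (b). Clearly (b) implies (c).

Assume (c), and identify the two algebras with a single algebra $\cU$. Let $(z,B(h'))$ be the initial seed of the first, and give $\cU$ its standard grading. By Lemma~\ref{lowdegree}, $\cU$ has nothing in negative degree, and its degree $0$ part has transcendence degree $21$.

Consider the seeds $(x,B(h))$ obtained from the initial seed of $\cU(B_0)$ by block mutations. For all of them, $h\in H$. Their variables are homogeneous by Lemma~\ref{diagonal}, so Lemma~\ref{kernel} applies. In each such seed, the $21$ marker variables have degree $0$. A cluster is algebraically independent, so no further variable can have degree $0$, and $v_s\ge1$ for all $s$.

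Choose one of these seeds for which $\sum_s v_s$ is as small as possible. Mutating the block of a node $s$ replaces $v_t$ by $p_t-v_t$ for the four nodes $t$ in that block. By Lemma~\ref{kernel}, this changes the sum by $4(p_s-2v_s)$. So $p_s\ge 2v_s$ for every $s$.

Each $z_k$ has degree at most $1$. By Lemma~\ref{lowdegree}, it is a polynomial in those $x_l$ which have degree at most $1$. The $261$ elements $z_k$ are algebraically independent, so all the $x_l$ have degree at most $1$. Applying Lemma~\ref{lowdegree} to the seed $(z,B(h'))$, we see that each $x_l$ is a polynomial in the $z_k$. Thus $x$ and $z$ generate the same polynomial ring.

By Lemma~\ref{recover}, a renumbering of the vertices takes $B(h')$ to $\pm B(h)$ and matches the variables up to scalars. It sends markers to markers, since these are the vertices of degree $0$ in both seeds. Lemma~\ref{rigid} gives $h'=h\in H$, and~\eqref{membership} gives (a). \qed

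\medskip

\textbf{Remark:} The matrix $(a_{st})$ is a symmetric generalized Cartan matrix, and mutating at $s^+$ and $s^-$ acts on the marker rows as a simple reflection of its Weyl group. Weyl group actions of this kind, by mutation around cycles of vertices, come from Inoue, Lam and Pylyavskyy~\cite{ILP} and Inoue, Ishibashi and Oya~\cite{IIO}. Ours is the case of cycles of length two. Block mutation is the classical operation of folding, here by a Klein four-group. On the nontrivial eigenspaces of the folding, the inner products of the roots are free of the sign conditions on a Cartan matrix. This is what allows a subgroup of Mihailova's type to appear. Her subgroup was used to produce undecidable orbit problems for integer matrices in~\cite{BMV}.

\medskip

\textbf{Remark:} Like the algebra in~\cite{Spe}, the algebra $\cU=\cU(B(h))$ is not finitely generated. Give it the standard grading of the initial seed, and let $\mathfrak m$ be the ideal of positive degree. Let $x$ be any seed reached by block mutations. Its standard grading commutes with the given one and, by Lemma~\ref{lowdegree}, has the same degree $0$ part. So it defines the same ideal $\mathfrak m$. The core variables of $x$ have degree $1$ in that grading, so they lie in $\mathfrak m$ but not in $\mathfrak m^2$. In the given grading, mutating a block of smallest total degree always increases $\sum_s v_s$, so the degrees of these variables are unbounded as $x$ varies. Hence $\mathfrak m$ is not a finitely generated ideal. Our argument therefore leaves open whether the isomorphism problem is decidable for finitely generated upper cluster algebras, and whether finite generation is itself decidable.

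\end{document}
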